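\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Regularity and singularity at the centre for self-gravitating\\ scalar fields of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when a spherically symmetric solution of the Einstein--scalar field equations, in Christodoulou's class of bounded variation (BV), breaks down at the centre. Let $\mu=2m/r$. We prove that the end point of the axis is regular if and only if $\sqrt\mu\in L^2(dr/r)$ along its past light cone, that is, if and only if the blue-shift along that cone is finite. No smallness is assumed inside the cone. The exponent $2$ cannot be raised. We construct a naked singularity, from asymptotically flat and absolutely continuous data, at which $\mu$ tends to zero from all directions and $\sqrt\mu\in L^q(dr/r)$ for every $q>2$. So the criterion ``$\mu\to0$ implies regularity'', which holds for $C^1$ solutions and is invoked for BV solutions in the proof of weak cosmic censorship, is false in the BV class. For continuous BV data, our first theorem gives what that proof needs from the criterion: every first singularity has infinite blue-shift.
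\end{abstract}

{\small\noindent\textbf{Keywords:} Einstein--scalar field equations; bounded variation; extension criterion; naked singularity; weak cosmic censorship.}

\section{Introduction}

We consider spherically symmetric solutions of
\begin{equation}\label{ESF}
\mathrm{Ric}(\mathbf g)=2\,d\phi\otimes d\phi,\qquad \Box_{\mathbf g}\phi=0,
\qquad \mathbf g=-\Omega^2du\,dv+r^2d\sigma_{S^2}.
\end{equation}
The Hawking mass $m$ is defined by $1-2m/r=|\nabla r|^2$. Put
\[
\lambda=\partial_vr,\quad \nu=\partial_ur,\quad \mu=\frac{2m}r,\quad K=\frac1{1-\mu},\quad
\theta=\frac{r\partial_v\phi}{\lambda},\quad \zeta=\frac{r\partial_u\phi}{\nu},\quad h=\theta+\phi .
\]
Then \eqref{ESF} becomes
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_u\lambda=\partial_v\nu=(K-1)\lambda\nu/r,\\
&2\partial_um=\zeta^2\nu/K,\qquad 2\partial_vm=\theta^2\lambda/K,\\
&\partial_u\partial_v(r\phi)=\phi\,\partial_u\lambda,
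\end{aligned}\right.
\end{equation}
with $r=m=0$ on the axis $\{u=v\}$. The free datum is the function $h=\partial_r(r\phi)$ on an outgoing cone. The system is invariant under $(r,m,\phi)\mapsto(ar,am,\phi+b)$, and so is the total variation of $h$.

Christodoulou developed the theory of \eqref{sys} in a series of papers. He found a criterion for the formation of trapped surfaces \cite{C91}, solved the equations for data of bounded variation \cite{C93}, and constructed naked singularities \cite{C94}. In \cite{C99} he showed that naked singularities are unstable, which is the weak cosmic censorship theorem for this model. The instability is driven by the blue-shift
\begin{equation}\label{gamma}
\gamma=\int_{\cN}\frac{\mu}{1-\mu}\,\frac{|dr|}{r}
\end{equation}
along the past light cone $\cN$ of the first singularity, and it requires $\gamma=\infty$.

The case $\gamma<\infty$ is set aside in \cite[Section 2]{C99} as follows. Finiteness of $\gamma$ implies $\mu\to0$ along $\cN$, and the extension criterion of \cite{C93} is then invoked: a point of the axis is regular if $\mu\to0$ as the point is approached from its causal past. Liu and Li \cite{LL} argue in the same way. However, the extension principle \cite[Theorem 5.1]{C93} concerns $C^1$ solutions, and it asks for $\mu$ to be small inside the cone as well as on it; see the accounts in \cite{CK,LW}. The criterion of An and Tan \cite{AT}, which is phrased in terms of the blue-shift, is also a $C^1$ criterion. The censorship theorem, in contrast, is a statement about BV and absolutely continuous data. Singh \cite[Section 1]{S} records infinite blue-shift as an assumption of its BV version. Table 1.1 lists the relevant results.

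\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
\multicolumn{2}{|c|}{Earlier results}\\ \hline
$C^1$ & Extension if $\mu$ is small in the causal past \cite{C93}; a blue-shift criterion \cite{AT}.\\ \hline
BV & Global existence if the variation on a whole outgoing cone is small \cite{C93}.\\ \hline
BV & Instability of first singularities with $\gamma=\infty$ \cite{C99,LL}.\\ \hline
Examples & Naked singularities \cite{C94,S,Z} and exterior regions \cite{CK}, all with $\mu\not\to0$ on $\cN$.\\ \hline
\end{tabular}\\[1ex]
Table 1.1
\end{center}

This leaves two questions. Does $\mu\to0$ imply regularity in the BV class? Must a first singularity of a BV solution have infinite blue-shift? We show that the answers are no and yes, respectively.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
\multicolumn{2}{|c|}{BV solutions with $\sqrt\mu\in L^q(\cN,|dr|/r)$}\\ \hline
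$q\le2$ & The vertex of $\cN$ is regular (Theorem \ref{T1}).\\ \hline
$q>2$ & The vertex can be a naked singularity, with $\mu\to0$ uniformly (Theorem \ref{T2}).\\ \hline
\end{tabular}\\[1ex]
Table 1.2
\end{center}

The difficulty in the regularity theorem is that information on $\cN$ gives no direct control near the axis, where a small strong-field core might survive up to the vertex. We exclude this by solving the wave equation inwards from the weak-field region. If a core emits and absorbs little, its field is close to a positive solution of a Volterra equation, up to a constant factor. Positivity of the mass forces this factor to be small, and then the mass of the core is small too. This is a local and quantitative relative of the dispersal argument in \cite{C87}.

For the counterexample we prescribe $\phi$ on the axis and solve towards the past, where the blue-shift acts as damping. Singh \cite{S} used backward evolution, from data on $\cN$, to avoid the blue-shift instability. Our field oscillates with amplitude about $Aj^{-1/2}$ at scale $e^{-j}$. The amplitudes tend to zero, but their squares add up to an infinite blue-shift. For large $A$ the resulting damping makes the variation of the initial datum finite. Spreading small amplitudes over many scales, so that only their squares accumulate, is a device known from ill-posedness theorems for the Navier--Stokes equations \cite{BP,Y,DY}.

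We use BV solutions in the sense of \cite{C93}; the definition is reproduced in \cite[Section 2]{LO}. On a compact domain in which $\nu<0<\lambda$, such a solution has the following properties. The functions $\lambda$ and $|\nu|$ lie between positive constants, $\theta$ and $\zeta$ are bounded, and $h$ has uniformly bounded variation on outgoing cones.

\begin{definition}\label{D}
Let $u_0<0$, $O=(0,0)$ and $\cQ=\{u_0\le u\le v\le0\}\setminus\{O\}$. A \emph{central development} is a solution of \eqref{sys} on $\cQ$, with $\nu<0<\lambda$ and $\lambda(u_0,\cdot)=1$, which is BV on $\cQ\cap\{u\le u_1\}$ for every $u_1<0$. We write $\cN=\cQ\cap\{v=0\}$ and define $\gamma$ by \eqref{gamma}. The vertex $O$ is \emph{regular} if the solution is BV on the closed triangle $\cQ\cup\{O\}$, and \emph{singular} otherwise.
\end{definition}

The causal past of the first singularity in \cite{C99} is a central development. Our two results are the following.

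\begin{theorem}[Regularity]\label{T1}
The vertex of a central development is regular if and only if $\gamma<\infty$.

Suppose in addition that the central development is part of the maximal BV development of data given on a complete outgoing cone, and that the initial function $h$ is continuous at the sphere $(u_0,0)$. If $\gamma<\infty$, then the maximal development contains a neighbourhood of $O$.
\end{theorem}

\begin{theorem}[Singularity]\label{T2}
There is an absolutely continuous function $h_0$ on $[0,\infty)$, of finite total variation, of class $C^1$ except at one point, and with $h_0=O(r^{-3})$ at infinity, whose maximal BV development has the following properties. It is covered by coordinates $(s,r)\in(0,1]\times[0,\infty)$, where $s$ is constant on outgoing cones and $2s$ is the proper time that remains on the axis before its end point $O$. Moreover:
\begin{itemize}
\item[(i)] $\sup_{r\ge0}\,(\mu+\phi^2+\theta^2+\zeta^2)(s,r)\lesssim 1/\log(1/s)$ as $s\to0$.
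\item[(ii)] On the past cone of $O$ we have $\mu\sim1/\log(1/r)$ as $r\to0$. The vertex $O$ is singular, and the scalar curvature is unbounded along the axis.
\item[(iii)] There are no trapped spheres, every outgoing cone reaches $r=\infty$ with finite Bondi mass, and future null infinity is incomplete.
\end{itemize}
\end{theorem}

\begin{remark}
(i) By Lemma \ref{Lbound} below, $\gamma<\infty$ is equivalent to $\sqrt\mu\in L^2(\cN,|dr|/r)$. Since $\mu\le1$, the two theorems give Table 1.2.

(ii) For continuous BV data, and in particular for absolutely continuous data, Theorem \ref{T1} justifies the reduction to $\gamma=\infty$ in \cite{C99,LL}. If $h$ jumps exactly across $\cN$, the theorem still gives the BV bounds in the whole past of $O$. We make no claim about the other side of the jump.

(iii) Theorem \ref{T2} does not conflict with the $C^1$ extension principle, because $h_0\notin C^1$. It does not conflict with the instability theorems of \cite{C99} either: they apply to it, since $\gamma=\infty$.

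(iv) In Theorem \ref{T2} the metric coefficients converge uniformly to their Minkowski values as $s\to0$; see \eqref{coef}. Thus the rescalings of this naked singularity about $O$ converge to flat space.
\end{remark}

Section 2 contains the proof of Theorem \ref{T1}, and Section 3 that of Theorem \ref{T2}. The Appendix checks that the function constructed in Section 3 defines a BV solution of the full system.

\smallskip
\noindent\emph{Notation.} The letter $C$ denotes absolute constants, and $C_\beta$ constants that depend only on $\beta$. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. For an interval $I$ of values of $v$, $|dh|_u(I)$ is the total variation of the measure $\partial_vh(u,\cdot)$ on $I$. In a central development we put $R(u)=r(u,0)$ and $\mu_0(u)=\mu(u,0)$.

\section{Analysis of regularity}

Throughout this section we fix a central development. On an outgoing cone we have $r\partial_rK=K(1-K+\theta^2)$, which gives $1\le K\le1+\sup\theta^2$. By \eqref{sys}, the functions $m$ and $\lambda$ are nonincreasing in $u$, while $m$ and $|\nu|$ are nondecreasing in $v$. In particular $\lambda\le1$, so $R(u)\le|u|\to0$. Away from the axis, $r,m,\phi$ and $\lambda$ are locally Lipschitz.

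\subsection{Preliminaries}

The one substantial result that we quote is the small data theorem.

\begin{theorem}[{\cite[Section 6]{C93}}]\label{small}
BV data on an outgoing cone have a unique BV development, and uniqueness holds in domains of dependence. There is $\eps_C>0$ such that the development is global whenever the total variation of $h$ on the initial cone is at most $\eps_C$.
\end{theorem}

We use coordinates adapted to a point $q=(u_q,v_q)$ with $u_q<v_q<0$. Rescale so that $r(q)=1$. On the triangle $\Delta(q)=\{u_q\le u\le v\le v_q\}$ put
\[
x=1-r(u,v_q),\qquad y=1-r(u_q,v),\qquad a=-r_x,\qquad b=-r_y,\qquad \psi=r\phi .
\]
Then $a(x,0)=b(0,y)=1$, $\zeta=-r\phi_x/a$, $\theta=-r\phi_y/b$ and $h=-\psi_y/b$. The system \eqref{sys} gives
\begin{gather}
r_{xy}=-a_y=-b_x=\frac{(K-1)ab}{r},\qquad \psi_{xy}=V\psi,\quad V=\frac{(K-1)ab}{r^2},\label{c1}\\
2m_x=-\frac{\zeta^2a}{K},\quad 2m_y=-\frac{\theta^2b}K,\qquad
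\partial_x\log(Kb)=-\frac{\zeta^2a}r,\quad \partial_y\log(Ka)=-\frac{\theta^2b}r .\label{c2}
\end{gather}
Hence $0<a,b\le1$ and $r\ge1-x-y$. The functions $a,b$ are locally Lipschitz off the axis.

The first lemma keeps the past of the axis away from $\mu=1$. Inequality \eqref{prod} in its proof is a form of the Dray--'t Hooft relation for crossing null shells \cite{DtH}.

\begin{lemma}\label{Lbound}
We have $K\le K_*:=2^{14}e$ on $\cQ$.
\end{lemma}

\begin{proof}
By continuity it is enough to consider $v<0$. Fix $q$ as above and let $\Lambda=\sup_{\Delta(q)}K<\infty$. After replacing $q$ by a point of $\Delta(q)$, we may assume that $K(q)\ge\Lambda/2$, while still $K\le\Lambda$ on $\Delta(q)$. The square $S=[0,\frac18]^2$ lies in $\Delta(q)$, and $r\ge\frac34$ on it.

Let $W=Kab$. By \eqref{c1}, $W=(r^2/2)_{xy}=-(rb)_x=-(ra)_y$. Therefore
\begin{equation}\label{Wint}
\iint_SW\ge\tfrac12\Big[(\tfrac34)^2-2(\tfrac78)^2+1\Big]=\frac1{64},\qquad
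\int_0^{1/8}W(x,0)\,dx\le1,\qquad\int_0^{1/8}W(0,y)\,dy\le1 .
\end{equation}
The wave equation can be written as $(\zeta a)_y=ab\theta/r$. Together with \eqref{c1} and \eqref{c2} it gives
\[
\Big(\frac{\zeta^2a}r\Big)_y=\frac{ab}{r^2}\big(2\theta\zeta+K\zeta^2\big),\qquad
\Big(\frac{(K-1)b}r\Big)_x=\frac{ab}{r^2}\big(2(K-1)-K\zeta^2\big).
\]
Since $\log W=\log(Kb)+\log a$, we obtain, in the sense of distributions,
\[
(\log W)_{xy}=-\frac{2ab}{r^2}(\theta\zeta+K-1)\le\frac{ab}{r^2}(\theta^2+\zeta^2).
\]
For fixed $y$, use \eqref{c2} and integrate by parts. As $b_x\le0$, $b\le1$ and $\log K\ge0$,
\[
\int_0^{1/8}\frac{\zeta^2ab}{r}\,dx=-\int_0^{1/8}b_x\,dx-\int_0^{1/8}b\,\partial_x\log K\,dx\le1+\log\Lambda .
\]
The same bound holds for $\theta$ with the variables exchanged. Thus
\[
\iint_S\frac{ab}{r^2}(\theta^2+\zeta^2)\le\tfrac12(1+\log\Lambda).
\]
Since $W(0,0)=K(q)\ge\Lambda/2$, it follows that
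\begin{equation}\label{prod}
W(x,y)\le\frac{2(e\Lambda)^{1/2}}{\Lambda}\,W(x,0)\,W(0,y)\qquad\text{on }S .
\end{equation}
Integrating over $S$ and using \eqref{Wint}, we get $\frac1{64}\le2(e/\Lambda)^{1/2}$.
\end{proof}

The second lemma describes how the variation of $h$ is transported, and how it controls $\theta$.

\begin{lemma}\label{Lvar}
{\rm(a)} Let $u_1<u_2<0$, and let $I\subset(u_2,0)$ be an interval with $\inf I>u_2$. Then
\begin{equation}\label{var}
|dh|_{u_2}(I)\le\sup_{v\in I}\frac{\lambda(u_1,v)}{\lambda(u_2,v)}
\Big(|dh|_{u_1}(I)+C\int_{u_1}^{u_2}\!\!\int_I|\theta|(\theta^2+\mu)\frac{\lambda|\nu|}{r^2}\,dv\,du\Big).
\end{equation}
{\rm(b)} On an outgoing cone, $d(r\theta)=r\,dh$. If $p$ is a point of the cone, then $|\theta|\lesssim\mu(p)^{1/2}$ at some point of the cone with $r(p)/2<r<r(p)$.
\end{lemma}

\begin{proof}
Let $\omega=(K-1)|\nu|/r=-\partial_u\log\lambda$. By \eqref{sys},
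\[
\partial_uh=\omega\,(h-\phi),\qquad \partial_v\omega=\frac{\lambda|\nu|}{r^2}\big(K\theta^2-2(K-1)\big).
\]
So $\omega$ is Lipschitz in $v$ off the axis, and we may differentiate the first equation in $v$. As an identity between measures in $v$,
\begin{equation}\label{meas}
\partial_u(\lambda\,dh)=\frac{\lambda^2|\nu|}{r^2}\,\theta\,\big(K\theta^2-3(K-1)\big)\,dv .
\end{equation}
Integrate in $u$, and use Lemma \ref{Lbound} and the monotonicity of $\lambda$. This proves (a).

The identity in (b) follows from $r\theta=rh-r\phi$ and $d(r\phi)=h\,dr$. The last assertion follows from $\int_0^{r(p)}\theta^2dr\le2K_*m(p)$.
\end{proof}

\subsection{Decay of the mass ratio}

The next lemma is the main step. It assumes nothing about the size of the data in the core $r<r(q)/8$, apart from the bound on their mass.

\begin{lemma}\label{Lcore}
There is an absolute constant $\eta>0$ with the following property. Let $q=(u_q,v_q)$ with $u_q<v_q<0$, and let $0<\eps\le\eta$. Suppose that $\mu(q)\le\eps^2$, and that the oscillation of $h(u_q,\cdot)$ on $\{r(q)/8<r<r(q)\}$ is at most $\eta\eps$. Then $\mu\le\eps^2/2$ at the point of the incoming ray $v=v_q$ where $r=r(q)/2$.
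\end{lemma}

\begin{proof}
We work in the coordinates $(x,y)$ on $\Delta(q)$. Subtracting a constant from $\phi$, we may assume that
\begin{equation}\label{in}
|\psi_y(0,y)|=|h(0,y)|\le\eta\eps\qquad\text{for }0<y<\tfrac78 .
\end{equation}
Since $m_x\le0$, it suffices to find $x_*\le\frac12$ with $2m(x_*,0)\le\eps^2/4$. We shall choose a small absolute constant $\beta\le\frac1{16}$, and then take $\eta$ small in terms of $\beta$.

\smallskip
\noindent\textbf{Step 1. Choice of an outgoing ray.} By \eqref{c2} and Lemma \ref{Lbound},
\[
\int_0^{1/2}\theta(0,y)^2dy+\int_0^{1/2}\zeta(x,0)^2dx\lesssim\eps^2 .
\]
The bound on $\theta$, the identity $\psi=r(h-\theta)$ and \eqref{in} give $|\phi(0,0)|\lesssim\eps$. On $y=0$ we have $\phi_x=-\zeta/r$ and $\psi_x=-\phi-\zeta$. Hence $\int_0^{1/2}|\psi_x(x,0)|\,dx\lesssim\eps$. By the weak type inequality for the Hardy--Littlewood maximal function, there is $x_*\in[\frac14,\frac12]$ such that
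\begin{equation}\label{out}
|\psi(x,0)-\psi(x_*,0)|\lesssim\eps\,(x_*-x)\qquad\text{for }0\le x\le x_* .
\end{equation}

\noindent\textbf{Step 2. Bounds on the geometry.} Put $z=K_*\eps^2/r$. Since $2m\le\eps^2$ on $\Delta(q)$, we have $K-1=K\mu\le z$. Let
\[
\cV F(x,y)=\int_0^x\!\!\int_0^yVF\,dy'dx'.
\]
Integrating \eqref{c1} along the two families of rays, with $r$ as the variable of integration, gives
\begin{equation}\label{geo}
e^{-z}\le a,b\le1,\qquad 0\le V\le\frac{K_*\eps^2a}{r^3},\qquad\int_0^xV\,dx'\le\frac zr,\qquad \cV1\le ze^z .
\end{equation}
Because $\cV^n1\le(\cV1)^n/n!$, a bounded function with $|F|\le B+\cV|F|$, where $B$ is constant, satisfies
\begin{equation}\label{gron}
|F|\le B\exp(ze^z).
\end{equation}
Let $\rho=\beta\eps^2$, and define $y_*$ by $r(x_*,y_*)=\rho$. Write $\ell=\log(1/\eps)$. Then
\[
y_*\le\int_\rho^{3/4}e^{K_*\eps^2/r}dr\le\tfrac34+C_\beta\,\eps^2\ell<\tfrac78 .
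\]
So \eqref{in} applies on the rectangle $P=[0,x_*]\times[0,y_*]$. On $P$ we have $z\le K_*/\beta$, and \eqref{geo} gives
\begin{equation}\label{dist}
(x_*-x)+(y_*-y)\le C_\beta\,r .
\end{equation}

\noindent\textbf{Step 3. Splitting the field.} On $P$ we have $\psi=\psi^0+\cV\psi$, where
\[
\psi^0(x,y)=\psi(x,0)+\psi(0,y)-\psi(0,0).
\]
Put $N=\psi^0(x_*,y_*)$ and $\chi=\psi^0-N$. Then $\psi=N\psi_1+\psi_2$, where
\[
\psi_1=1+\cV\psi_1,\qquad \psi_2=\chi+\cV\psi_2 .
\]
Correspondingly $\theta=N\theta_1+\theta_2$, with $\theta_i=-\partial_y\psi_i/b-\psi_i/r$.

Since $V\ge0$, the function $\psi_1$ is at least $1$ and is nondecreasing in both variables. So the two terms of $\theta_1$ have the same sign. By \eqref{geo} and \eqref{gron},
\begin{equation}\label{th1}
\frac1r\le-\theta_1\le\frac{\Phi(z)}r,\qquad \Phi(z)=(1+ze^z)\exp(ze^z).
\end{equation}
These bounds do not involve $\beta$.

Next write $\psi_2=\chi+w$, so that $w=\cV\chi+\cV w$. From \eqref{in}, \eqref{out} and \eqref{dist} we get $|\chi|\le C_\beta\eps r$. Then \eqref{geo} gives $\int_0^xV|\chi|\,dx'\le C_\beta\eps^3/r$, and hence $|\cV\chi|\le C_\beta\eps^3\ell$. By \eqref{gron} and \eqref{geo},
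\[
|w|\le C_\beta\,\eps^3\ell,\qquad |w_y|\le\int_0^xV\big(|\chi|+|w|\big)\,dx'\le C_\beta\,\frac{\eps^3\ell}r .
\]
On the ray $x=x_*$ we have the better bounds $|\chi_y|\le\eta\eps$ and $|\chi|\le\eta\eps(y_*-y)\le C_\beta\eta\eps r$. So $|\theta_2|\le C_\beta(\eta\eps+\eps^3\ell/r)$ on this ray. If $\eta$ is small in terms of $\beta$, it follows that
\begin{equation}\label{th2}
\int_\rho^{1-x_*}\theta_2^2\,dr\le C_\beta\big(\eta^2\eps^2+\eps^4\ell^2\big)\le\rho\qquad\text{on }x=x_* .
\end{equation}

\noindent\textbf{Step 4. The mass on the chosen ray.} All integrals are now taken along $x=x_*$. Since $0\le2m\le r$, we have $\int_\rho^{2\rho}\theta^2dr\le2K_*\rho$. The lower bound in \eqref{th1}, together with \eqref{th2}, yields
\[
\frac{N^2}{2\rho}\le\int_\rho^{2\rho}(N\theta_1)^2dr\le4K_*\rho+2\rho .
\]
Hence $N^2\le12K_*\rho^2$. Let $\rho_1=\eps^2/8$. For $r\ge\rho_1$ we have $z\le8K_*$, and at $r=\rho_1$ we have $2m\le\rho_1$. The upper bound in \eqref{th1} now gives
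\[
2m(x_*,0)\le\rho_1+\int_{\rho_1}^{1-x_*}\theta^2dr
\le\rho_1+\frac{2\Phi(8K_*)^2N^2}{\rho_1}+2\rho\le\Big(\frac18+C\beta^2+2\beta\Big)\eps^2 .
\]
Here $C$ is absolute. We fix $\beta$ so that the last bracket is at most $\frac14$.
\end{proof}

\subsection{From an annulus to a whole cone}

Define
\[
I(u)=\{v<0:\ r(u,v)\ge R(u)/16\},\qquad T(u)=|dh|_u(I(u)).
\]
We shall use the identity
\begin{equation}\label{ratio}
\partial_v\log\frac{|\nu|}{r}=\frac{(K-2)\lambda}{r}.
\end{equation}
For $v<v'$, it shows that $r(u,v)/r(u,v')$ is strictly decreasing in $u$ as long as $K<2$ between the two rays.

\begin{proposition}\label{Pann}
Let $\eps>0$ be smaller than a suitable absolute constant. If $\mu_0(u_1)\le\eps^2/4$ and $T(u_1)\le\eps^3$ for some $u_1$, then there is $v_*\in(u_1,0)$ such that
\[
|dh|_{v_*}\big((v_*,0)\big)\lesssim\eps^3 .
\]
\end{proposition}

\begin{proof}
Rescale so that $R(u_1)=1$. Relabel $u$ and $v$ by one increasing map fixing $0$, so that $\lambda(u_1,\cdot)=1$. Then $u_1=-1$ and $r(-1,v)=1+v$. By the maximal inequality for measures, there is $v_*\in[-\frac12,-\frac14]$ such that
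\begin{equation}\label{lip}
|dh|_{-1}(J)\lesssim\eps^3|J|\qquad\text{for all intervals $J$ with }v_*\in J\subset I(-1).
\end{equation}
For $-1\le u<v_*$ put
\[
\rho(u)=r(u,v_*),\qquad J(u)=\{v<0:\ r(u,v)\ge\rho(u)/8\}.
\]
Note that $J(-1)\subset I(-1)$. We make the bootstrap assumption that, for $-1\le u<\bar u$,
\begin{equation}\label{boot}
\lambda\ge\tfrac12\ \text{ and }\ K\le\tfrac32\ \text{ on }J(u),\qquad
|dh|_u(J)\le\eps^2|J|\ \text{ for all intervals }v_*\in J\subset J(u).
\end{equation}
By \eqref{ratio}, the intervals $J(u)$ decrease as $u$ increases in this range.

Let $\rho_j=2^{-j}\rho(-1)$. Since $\rho_0\ge\frac12$, we have $\mu(-1,v_*)\le\eps^2/(4\rho_0)\le\eps^2\rho_0$. By \eqref{boot}, the oscillation of $h$ on $\{\rho/8<r<\rho\}$ is at most $2\eps^2\rho\le\eta\eps\rho^{1/2}$. So we may apply Lemma \ref{Lcore} at the successive points of the ray $v=v_*$ with $\rho=\rho_j$ and $u<\bar u$, using $\eps\rho_j^{1/2}$ in place of $\eps$. We find $\mu\le\eps^2\rho_j$ at these points. By the monotonicity of $m$,
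\[
2m(u,v_*)\le4\eps^2\rho(u)^2\qquad\text{for }-1\le u<\bar u .
\]
Lemma \ref{Lvar}(b) and \eqref{boot} give $|r\theta|\lesssim\eps\rho^{3/2}+\eps^2r^2$ on $J(u)$. There $\rho\le8r$ and $r\le1$. Using also $2\partial_rm\le\theta^2$, we conclude that
\begin{equation}\label{decay}
|\theta|\lesssim\eps r^{1/2},\qquad\mu\lesssim\eps^2r\qquad\text{on }J(u).
\end{equation}
Because the intervals are nested, \eqref{decay} holds along the whole earlier part of each incoming ray through $J(u)$. Along such a ray,
\[
-\log\lambda=\int(K-1)\frac{|dr|}r\lesssim\eps^2,\qquad
\int|\theta|(\theta^2+\mu)\frac{\lambda|\nu|}{r^2}\,du\lesssim\eps^3\int_0^1\frac{dr}{r^{1/2}}\lesssim\eps^3 .
\]
Now \eqref{var} and \eqref{lip} give $|dh|_u(J)\lesssim\eps^3|J|$ for $v_*\in J\subset J(u)$.

For small $\eps$ this improves every bound in \eqref{boot}, up to and including $u=\bar u$ if $\bar u<v_*$. The bounds \eqref{boot} then persist for a short further time. For $\lambda$ and $K$ this follows from continuity. For the variation it follows from \eqref{var}, since the intervals remain nested and the integrand is locally bounded. The same argument starts the bootstrap at $u=-1$. Hence all the estimates hold for $-1\le u<v_*$.

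Finally, apply \eqref{var} with $u_1=-1$, $u_2=v_*$ and $I=[v',0)$, and let $v'\downarrow v_*$.
\end{proof}

\subsection{The proof of Theorem \ref{T1}}

By \eqref{sys}, $\lambda(u,0)\to e^{-\gamma}$ as $u\to0$. If $O$ is regular, then $\lambda$ is bounded below, and so $\gamma<\infty$.

Conversely, assume $\gamma<\infty$. Then $d\Gamma=\mu_0\,|dR|/R$ is a finite measure on $[u_0,0)$. The mass is nonincreasing along $\cN$. So, for $u$ near $0$, the set of earlier times $u'$ with $R(u')\le2R(u)$ has $\Gamma$-measure at least $\mu_0(u)/2$. Hence $\mu_0(u)\to0$, as in \cite[Lemma 2]{C99}.

We claim that $T(u)\to0$ as well. Take $u_1$ so close to $0$ that $\mu_0<\frac1{64}$ on $[u_1,0)$. On $I(u)$ we then have $\mu\le16\mu_0$ and $K<2$. By \eqref{ratio}, the intervals $I(u)$ decrease for $u\ge u_1$. On $I(u)$ we also have
\[
|\nu|\le|\nu(u,0)|,\qquad |\theta|\lesssim1+T(u),\qquad\int_{I(u)}(\theta^2+\mu)\,\lambda\,dv\lesssim\mu_0R ,
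\]
where the second bound comes from Lemma \ref{Lvar}(b). Consequently the quotient of the values of $\lambda$ in \eqref{var} is at most $\exp\big(C\Gamma([u_1,0))\big)$. This is at most $2$ when $u_1$ is near $0$, and we obtain
\begin{equation}\label{Tineq}
T(u)\le2\,|dh|_{u_1}(I(u))+C\int_{u_1}^u(1+T)\,d\Gamma .
\end{equation}
The function $T$ is locally bounded, so Gronwall's inequality shows that $M=\sup T<\infty$. Since $I(u)\subset(u,0)$, the first term on the right of \eqref{Tineq} tends to zero as $u\to0$. Therefore
\[
\limsup_{u\to0}T(u)\le C(1+M)\,\Gamma([u_1,0)).
\]
Letting $u_1\to0$ proves the claim.

Proposition \ref{Pann} now gives $v_*<0$ with $|dh|_{v_*}((v_*,0))\le\eps_C/2$. Extend $h$ on the cone $u=v_*$ beyond $v=0$ by its left limit there. By Theorem \ref{small}, these data have a global BV development, and it agrees with the given solution for $v_*\le u\le v<0$. So $O$ is regular.

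In the situation of the second assertion, the maximal development contains a neighbourhood of the compact segment $\cN\cap\{u\le v_*\}$. The measure $dh$ has no atom at $v=0$ on the initial cone. By \eqref{meas}, it has none on the cone $u=v_*$. Hence $|dh|_{v_*}((v_*,v_1))\le\eps_C$ for some $v_1>0$. Extend these data by a constant beyond $v_1$ and apply Theorem \ref{small}. The solution then exists on the triangle $\{v_*\le u\le v<v_1\}$, which is a neighbourhood of $O$. \qed

\section{Analysis of singularity}

We use Bondi coordinates with the time direction reversed. For a function $k(s,r)$ write $\bar k=\frac1r\int_0^rk\,dr'$. Given $h$, put
\begin{equation}\label{bondi}
\phi=\bar h,\qquad \theta=h-\bar h,\qquad g=\exp\int_0^r\theta^2\frac{dr'}{r'},\qquad c=\bar g,\qquad K=\frac gc,
\end{equation}
and $\mathbf g=-4gc\,ds^2+4g\,ds\,dr+r^2d\sigma_{S^2}$. As in \cite{C86}, the field equations reduce to
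\begin{equation}\label{eq}
\partial_sh+c\,\partial_rh=-c_r\,(h-\bar h);
\end{equation}
see also the Appendix. We solve \eqref{eq} on $\Sigma=(0,1]\times[0,\infty)$ in the direction of increasing $s$, with $h=f(s)$ on the axis and $h\to0$ as $s\to0$. The datum of Theorem \ref{T2} will be $h_0=h(1,\cdot)$.

\subsection{Construction of the field on the axis}

For parameters $A\ge1$ and $L\ge1$, let
\begin{equation}\label{prof}
\ell(s)=L+\log\frac1s,\qquad\delta(s)=A\,\ell(s)^{-1/2},\qquad f(s)=\delta(s)\sin(\log s).
\end{equation}
We always assume that $\delta(1)=AL^{-1/2}$ is smaller than a suitable absolute constant. Then $0\le s\delta'\le\delta^3$, and hence
\begin{equation}\label{slow}
|sf'(s)|\le2\delta(s),\qquad\delta(s)\le\delta(\sigma)\Big(1+\frac s\sigma\Big)^{1/10}\qquad(0<s,\sigma\le1).
\end{equation}
The constants in Subsections 3.1--3.3 do not depend on $A$ or $L$. We fix these two parameters in Subsection 3.4.

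Let $X$ be the set of continuous functions $k$ on $\Sigma$ such that
\begin{equation}\label{X}
|k(s,r)|\le\delta(s)\min\Big\{1,\Big(\frac{4s}r\Big)^2\Big\},\qquad|k(s,r)-f(s)|\le5\,\delta(s)\,\frac rs .
\end{equation}
This set is convex and closed under locally uniform convergence. It contains $f(s)\min\{1,(4s/r)^2\}$.

For $k\in X$, define $\theta$, $g$ and $c$ by \eqref{bondi} with $k$ in place of $h$. With $\delta=\delta(s)$, the bounds \eqref{X} give
\begin{equation}\label{theta}
|\bar k|\le\delta,\qquad|\bar k|\lesssim\frac{\delta s}{s+r},\qquad|\theta|\lesssim\frac{\delta\,sr}{(s+r)^2}.
\end{equation}
We also have the identities
\begin{equation}\label{cr}
c_r=\frac{g-c}r=\frac1{r^2}\int_0^rg\,\theta^2dr',\qquad c_{rr}=\frac{g\theta^2}{r^2}-\frac{2c_r}r .
\end{equation}
It follows that
\begin{equation}\label{coef}
1\le c\le g\le1+C\delta^2\le2,\qquad0\le c_r\lesssim\frac{\delta^2sr}{(s+r)^3},\qquad|c_{rr}|\lesssim\frac{\delta^2s}{(s+r)^3}.
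\end{equation}

\subsection{Estimates for the linear problem}

Fix $k\in X$. The \emph{rays} are the solutions of $dr/ds=c(s,r)$. Followed towards decreasing $s$, a ray ends in one of three ways.
\begin{itemize}
\item An \emph{interior ray} ends on the axis at $(\sigma,0)$, with $\sigma>0$.
\item An \emph{exterior ray} ends at $(0,\sigma)$, with $\sigma>0$.
\item The remaining rays end at $(0,0)$.
\end{itemize}
In the first two cases we call $\sigma$ the label of the ray. Since $c$ extends continuously to $s=0$, each end point occurs. By \eqref{coef}, an interior or exterior ray is determined by its label.

There is exactly one ray of the third kind, and we call it $\cN$. Indeed, the distance $d(s)$ between two such rays satisfies $d\le s$ and $d'\le d/(2s)$. So $s^{-1/2}d$ is nonincreasing and tends to zero at $s=0$, which forces $d=0$.

Define $h=\cT k$ by solving
\begin{equation}\label{lin}
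\frac{dh}{ds}=-c_r\,(h-\bar k)
\end{equation}
along the rays. The starting value is $f(\sigma)$ on an interior ray and $0$ on an exterior ray. On $\cN$ we put
\[
h(s)=\int_0^s\exp\Big(-\int_{s'}^sc_r\Big)\,c_r\,\bar k\,ds' .
\]
For a ray with label $\sigma$, let $G=G(s,\sigma)$ be the integral of $c_r\,ds$ from its starting point up to $s$. Then $|\partial r/\partial\sigma|=e^G$.

\begin{lemma}\label{Llin}
We have $|h|\le\delta(s)$. Off $\cN$, the function $h$ is $C^1$, and on a ray with label $\sigma$,
\begin{equation}\label{hr}
|h_r|\le\frac52\,\frac{\delta(\sigma)}\sigma\,e^{-2G}\quad\text{if }\sigma\le1,\qquad
|h_r|\lesssim\sigma^{-3}e^{-2G}\quad\text{if }\sigma\ge1 .
\end{equation}
Moreover $h$ satisfies \eqref{X}, and $|h|\lesssim\delta^3(s/r)^3$ for $r\ge4s$.
\end{lemma}

\begin{proof}
Since $c_r\ge0$, each value of $h$ is an average of the starting value and of earlier values of $\bar k$. As $\delta$ is increasing, $|h|\le\delta(s)$.

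The variation of constants formula and \eqref{theta}--\eqref{coef} show that $h$ is $C^1$ off $\cN$. Along a ray, $p=h_r$ satisfies
\[
\frac{dp}{ds}=-2c_r\,p+F,\qquad F=-c_{rr}(h-\bar k)+\frac{c_r\theta}r .
\]
Its starting value is $-f'(\sigma)$ on an interior ray and $0$ on an exterior ray. On both kinds of ray we have $s+r\ge(s+\sigma)/2$. Hence
\[
|F|\lesssim\frac{\delta(s)^3s}{(s+\sigma)^3},\qquad c_r\le\frac1{10(s+\sigma)},\qquad e^G\le\Big(1+\frac s\sigma\Big)^{1/10}.
\]
By \eqref{slow}, the integral $\int e^{2G}|F|\,ds$ along the ray is $O(\delta(\sigma)^3/\sigma)$ if $\sigma\le1$. It is $O(\sigma^{-3})$ if $\sigma\ge1$. Together with $|f'(\sigma)|\le2\delta(\sigma)/\sigma$, this proves \eqref{hr}.

If $r\le s/2$, the ray through $(s,r)$ is interior and has $s/2\le\sigma\le s$. So $|h_r|\le5\delta(s)/s$, which gives the second bound in \eqref{X}. For $r\ge s/2$ that bound follows from $|h-f|\le2\delta$.

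If $r\ge4s$, the ray is exterior, and its radius has been at least $r/2$ throughout. Thus $|h|\le\int c_r|\bar k|\,ds'\lesssim\delta^3(s/r)^3$. This gives the first bound in \eqref{X}.
\end{proof}

\begin{proposition}\label{Pfix}
The map $\cT$ has a fixed point in $X$.
\end{proposition}

\begin{proof}
For $0<s_0<1$, let $\cT_{s_0}k$ be the solution of \eqref{lin} on $\{s\ge s_0\}$ which equals $f(s)$ on the axis and equals the constant $f(s_0)$ on $\{s=s_0\}$. Since $c_r\ge0$ and $|\cT k|\le\delta$,
\[
|\cT k-\cT_{s_0}k|\le2\delta(s_0)\qquad\text{on }\{s\ge s_0\}.
\]
On $\{s\ge s_0\}$ the functions $c$, $c_r$ and $\bar k$ are bounded and Lipschitz in $r$, uniformly in $k\in X$. So the functions $\cT_{s_0}k$ are uniformly Lipschitz.

If $k_n\to k$ in $X$, then these three coefficients converge locally uniformly, by \eqref{theta} and \eqref{cr}. Uniqueness for the linear problem then gives $\cT_{s_0}k_n\to\cT_{s_0}k$ locally uniformly.

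Since $\delta(s_0)\to0$ as $s_0\to0$, it follows that $\cT k$ is continuous, also across $\cN$. It also follows that $\cT X$ is locally equicontinuous and that $\cT$ is a continuous map. By Lemma \ref{Llin}, $\cT X\subset X$. The Arzel\`a--Ascoli and Schauder--Tychonoff theorems finish the proof.
\end{proof}

From now on $h=k$ is such a fixed point. It is continuous, and it solves \eqref{eq} classically off $\cN$.

\subsection{Lower bound for the blue-shift}

\begin{lemma}\label{Llow}
There is an absolute constant $\kappa\in(0,1]$ such that
\[
c_r(s,r)\ge\kappa\,\frac{\delta(s)^2}{s}\qquad\text{for }\ \frac s2\le r\le3s .
\]
\end{lemma}

\begin{proof}
Let $0\le z\le\frac12$. By \eqref{coef}, the ray through $(s,sz)$ has label $\sigma=s(1-z)+O(\delta^2s)$, and $h$ changes by $O(\delta^3)$ along it. Using \eqref{slow} and $s\delta'\le\delta^3$, we get
\[
h(s,sz)=\delta(s)\,H_{\log s}(z)+O\big(\delta(s)^3\big),\qquad H_\tau(z)=\sin\big(\tau+\log(1-z)\big).
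\]
No $H_\tau$ is constant on $[0,\frac12]$, so $H_\tau-\bar H_\tau$ does not vanish identically there. Its norm in $L^2(0,\frac12)$ is a positive, continuous and periodic function of $\tau$, and is therefore bounded below. For small $\delta(1)$ we conclude that
\[
\int_0^{s/2}\theta(s,r')^2dr'\gtrsim\delta(s)^2s .
\]
Now use \eqref{cr} and $g\ge1$.
\end{proof}

\subsection{Estimates for the total variation}

We fix $A=\kappa^{-1/2}$, and then fix $L$ so large that $\delta(1)$ is as small as required above. Lemma \ref{Llow} becomes
\begin{equation}\label{low}
c_r\ge\frac1{s\,\ell(s)}\qquad\text{for }\ \frac s2\le r\le3s .
\end{equation}

\begin{lemma}\label{LBV}
For each $s\in(0,1]$ the function $h(s,\cdot)$ is absolutely continuous, and
\[
\int_0^\infty|h_r(s,r)|\,dr\lesssim\ell(s)^{1/2}.
\]
\end{lemma}

\begin{proof}
A ray of either kind with label $\sigma$ lies in the sector $s'/2\le r\le3s'$ for all $s'\ge2\sigma$. So \eqref{low} gives
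\[
e^{-G(s,\sigma)}\le\frac{\ell(s)}{\ell(2\sigma)}\qquad\text{for }\sigma\le s/2 .
\]
On each side of $\cN$, change variables from $r$ to $\sigma$, with $|dr|=e^Gd\sigma$. By \eqref{hr} and $G\ge0$,
\[
\int_0^\infty|h_r|\,dr\lesssim\ell(s)\int_0^{s/2}\frac{d\sigma}{\sigma\,\ell(2\sigma)^{3/2}}
+\int_{s/2}^1\frac{d\sigma}{\sigma\,\ell(\sigma)^{1/2}}+\int_1^\infty\frac{d\sigma}{\sigma^3}
\lesssim\ell(s)^{1/2}.
\]
The function $h(s,\cdot)$ is continuous, is $C^1$ except at one point, and has an integrable derivative. Hence it is absolutely continuous.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By Lemmas \ref{Llin} and \ref{LBV}, the function $h_0=h(1,\cdot)$ has the stated regularity and decay. By the Appendix, $h$ defines a BV solution of \eqref{sys} on $\Sigma$. By uniqueness it is a development of $h_0$. On the axis $g=c=1$, so $-2s$ is proper time there.

\smallskip
(i) The bounds on $\phi$ and $\theta$ are in \eqref{theta}. Formula \eqref{zeta} below gives $|\zeta|\le\int_0^\infty|\theta|\,dr/r\lesssim\delta$. Finally, by \eqref{cr} and \eqref{coef},
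\begin{equation}\label{mu}
\mu=\frac{rc_r}g\lesssim\frac{\delta(s)^2s}{s+r}.
\end{equation}

(ii) The ray $\cN$ is the past cone of $O$, and $s\le r\le2s$ on it. By \eqref{low} and \eqref{mu}, $\mu\sim1/\ell(s)$ on $\cN$. Hence $\gamma=\infty$, and $O$ is singular by the elementary half of Theorem \ref{T1}. Any larger development would contain $O$, so $\Sigma$ is maximal.

The scalar curvature is $2|\nabla\phi|^2=2\theta\zeta/(Kr^2)$. As $r\to0$ we have $\theta=-\frac12f'r+o(r)$ and $\zeta=\frac12f'r+o(r)$. So on the axis the curvature equals $-\frac12f'(s)^2$. At $s=e^{-n\pi}$ this is $-\delta(s)^2/(2s^2)$, which tends to $-\infty$ as $n\to\infty$.

\smallskip
(iii) On each outgoing cone, $r$ increases from $0$ to $\infty$ and $\mu<1$. By \eqref{mu}, the Bondi mass is $O(\delta(s)^2s)$.

Label the rays by their radius $v$ on the initial cone, so that $\lambda=\partial_vr\le1$. The quotient metric is then $4g\lambda\,ds\,dv$. Thus $g\lambda\,|ds|$ is an affine line element on each ray, and each ray has affine length at most $2$. Since $1\le g\le2$, this normalization agrees, within a fixed factor, with the one obtained by parallel transport along the initial cone. The affine lengths of the incoming rays therefore stay bounded as $v\to\infty$. This is the meaning of incompleteness of future null infinity. \qed

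\section*{Appendix}

We check that the fixed point $h$ defines a BV solution of \eqref{sys}. All statements below concern compact subsets of $\Sigma$. Let $D=\partial_s+c\,\partial_r$, which is the derivative along the rays.

By Lemmas \ref{Llin} and \ref{LBV}, the function $\partial_sh=-ch_r-c_r\theta$ is bounded near the axis, and its $L^1$ norm in $r$ is bounded. Since $\theta/r$ is bounded, \eqref{bondi} gives $\partial_sg=O(r)$. Hence $\phi$, $g$, $c$, $c_r$ and $m=\frac r2(1-c/g)$ are Lipschitz.

Differentiating the equation of the rays gives $D\lambda=c_r\lambda=(K-1)c\lambda/r$. This is the first line of \eqref{sys}. Equation \eqref{eq} then reads $D(\lambda h)=\phi\,D\lambda$, which is the third line. The equation $2m_r=\theta^2/K$ follows directly from \eqref{bondi}.

Write \eqref{eq} as $\partial_sh+\partial_r(ch)=\phi\,c_r$ and integrate from the axis. For $\zeta=rD\phi/c$ this gives
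\begin{equation}\label{zeta}\tag{A.1}
\zeta+\phi=\frac1c\Big(f+\int_0^r\phi\,c_r\,dr'\Big),\qquad\text{that is,}\qquad c\,\zeta=-\int_0^rc\,\theta\,\frac{dr'}{r'} .
\end{equation}
Next apply $D$ to $2m_r=\theta^2/K$, using
\[
\partial_rD=D\partial_r+c_r\partial_r,\qquad D\theta=-c_r\theta-\frac{c\zeta}r,\qquad D\frac1K=-\frac{2Dm}r+\frac{c_r}K .
\]
The result is
\[
\partial_r(2g\,Dm)=-\frac{2c^2\theta\zeta}{r}=\partial_r\big((c\zeta)^2\big).
\]
Both $Dm$ and $\zeta$ vanish on the axis. So $2Dm=c\,\zeta^2/K$, which is the remaining equation of \eqref{sys}.

Finally, choose null coordinates with $\lambda=1$ on the initial cone and $u=v$ on the axis. By \eqref{coef}, $\lambda$ is positive and Lipschitz. So is $|\nu|=c\,\lambda(u,u)$. By \eqref{zeta}, $\partial_u(r\phi)=\nu(\zeta+\phi)$ is Lipschitz. By Lemma \ref{LBV}, $\partial_v(r\phi)=\lambda h$ has uniformly bounded variation on outgoing cones. These four functions are continuous up to the axis, where $\lambda+\nu=0$ and $(\partial_u+\partial_v)(r\phi)=0$. Since $\phi$ is Lipschitz as well, all the conditions in the definition of a BV solution \cite{C93,LO} hold.

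\end{document}
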